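\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newenvironment{theoremprime}{\begin{trivlist}\it\item[\hspace{\labelsep}{\bf Theorem 1$'$}]}{\end{trivlist}}
\newenvironment{proof}{\begin{trivlist}\item[\hspace{\labelsep}{\it Proof.}]}{\hfill$\square$\end{trivlist}}
\newcommand{\head}[1]{\bigskip\begin{center}\large #1\end{center}\nopagebreak\smallskip}
\newcommand{\Var}{\mathop{\rm Var}\nolimits}
\newcommand{\Arg}{\mathop{\rm Arg}\nolimits}
\newcommand{\Imag}{\mathop{\rm Im}\nolimits}
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\CC{\mathbb C}

\begin{document}

\begin{center}
{\large\bf CENTRAL LIMIT THEOREM FOR INTEGER-VALUED\\[.4pc]
HEIGHT FUNCTIONS UP TO THE ROUGHENING POINT}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\head{1. INTRODUCTION}

A \emph{height function} on a finite connected graph $G=(V,E)$ is a map $h:V\to\ZZ$, where maps that differ by a constant are identified. Multiple edges are allowed. Give each edge $e$ a direction, from $e^-$ to $e^+$, and a \emph{weight} $w_e:\ZZ\to[0,\infty)$. These data define the probability measure
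\begin{equation}\label{eq:P}
P(h):=\frac1Z\prod_{e\in E}w_e\bigl(h(e^+)-h(e^-)\bigr).
\end{equation}
We always assume that the product is not identically zero. For the weights considered below, the normalizing sum $Z$ is then finite and positive.

\begin{remark}\label{rm:bc}
\normalfont Boundary conditions are covered by (\ref{eq:P}). If $h$ is prescribed on a set of vertices, merge this set into a single vertex $o$, put $h(o)=0$, and translate the weights of the adjacent edges by the prescribed values.
\end{remark}

The basic example is the \emph{discrete Gaussian model}, or integer-valued Gaussian free field, where $w_e(m)=e^{-\beta m^2/2}$. Take the box $\Lambda_n=[-n,n]^2\cap\ZZ^2$ with zero boundary values, and let $\sigma_n^2$ be the variance of $h(0)$. For large $\beta$ this variance is bounded. Fr\"ohlich and Spencer \cite{FS} discovered that for small $\beta$ it grows logarithmically; other proofs of delocalization are given in \cite{AHPS,EL}. Lammers \cite{L} proved that there is no intermediate rate of growth and that the transition point belongs to the delocalized phase. Together with monotonicity in $\beta$ and the Gaussian upper bound (see \cite{FP,AHPS}), this gives the following picture. There is a \emph{roughening point} $\beta_c\in(0,\infty)$ such that $\sigma_n$ is bounded for $\beta>\beta_c$, while for each $\beta\le\beta_c$ and all large $n$
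\begin{equation}\label{eq:log}
C_1\log n\le\sigma_n^2\le C_2\log n\qquad(C_1,C_2>0).
\end{equation}

A second example is the \emph{six-vertex model} with parameter $c$. Its configurations are the maps $H:\Lambda_n\to\ZZ$ that change by $\pm1$ along each edge and equal $0$ at the even and $1$ at the odd boundary sites. The probability of $H$ is proportional to $c^{N(H)}$, where $N(H)$ counts the unit squares such that $H$ is constant on both diagonals. For $1\le c\le2$, the variance of $H(0)$ again satisfies (\ref{eq:log}); see \cite{DHLRR} for $c=1$ and \cite{DKMO} for the whole interval.

In both models the fluctuations are expected to be Gaussian whenever they are unbounded. For the discrete Gaussian model, Bauerschmidt, Park and Rodriguez \cite{BPR} proved convergence to the Gaussian free field, and Park \cite{Pa} proved a central limit theorem for the heights at individual points. These works use the renormalization group and, for the nearest-neighbour model, require $\beta$ to be small. For the six-vertex model, Gaussian limits are known at and near the free-fermion point $c=\sqrt2$ \cite{Ke,GMT}. Wu \cite{W} obtained a pointwise central limit theorem for $c=1$, and convergence to the free field for $\sqrt3\le c\le2$ was established in \cite{DKLM}. To our knowledge, however, the limit law of a single height has not been identified throughout the rough phase $\beta\le\beta_c$, nor throughout the interval $1\le c\le2$.

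Bogachev and Su \cite{BS} solved a problem of the same type for the boundary of a Plancherel random Young diagram, another integer-valued field with logarithmic variance. They expressed the height at one point through the number of particles of a determinantal process on a half-line. Such a number is a sum of independent Bernoulli variables (see \cite{HKPV}), so it is asymptotically normal as soon as its variance diverges. This is the Costin--Lebowitz--Soshnikov theorem \cite{CL,So}. The whole question is thereby reduced to the first two moments.

The measures (\ref{eq:P}) are in general not determinantal. We show that the Bernoulli representation holds for them nevertheless, on every graph and at every temperature. The variance estimates (\ref{eq:log}) then suffice for the central limit theorem.

\head{2. MAIN RESULTS}

Let $\Phi$ be the standard normal distribution function. For an integer-valued random variable $X$ with mean $\mu$ and variance $\sigma^2>0$, set
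\begin{align*}
d(X)&:=\sup_{t\in\RR}\bigl|P\{X\le\mu+t\sigma\}-\Phi(t)\bigr|,\\
d_{\rm loc}(X)&:=\sup_{m\in\ZZ}\Bigl|P\{X=m\}-\frac{1}{\sigma\sqrt{2\pi}}\,e^{-(m-\mu)^2/2\sigma^2}\Bigr|.
\end{align*}

\begin{theorem}\label{th1}
In the discrete Gaussian model on $\Lambda_n$, for every $\beta\le\beta_c$ the random variable $h(0)/\sigma_n$ converges in distribution to ${\mathcal N}(0,1)$ as $n\to\infty$. Moreover,
$$
d\bigl(h(0)\bigr)=O\Bigl(\frac1{\sqrt{\log n}}\Bigr),\qquad
d_{\rm loc}\bigl(h(0)\bigr)=O\Bigl(\frac1{\log n}\Bigr).
$$
\end{theorem}

\begin{theoremprime}
In the six-vertex model on $\Lambda_n$, the same two estimates hold for the integer-valued random variable $H(0)/2$, for every $c\in[1,2]$.
\end{theoremprime}

The order of the first estimate is optimal, since by the second one the distribution has an atom of order $1/\sqrt{\log n}$.

Both theorems are special cases of a statement about arbitrary graphs. Call a weight $w$ \emph{admissible} if its generating function has the form
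\begin{equation}\label{eq:adm}
\sum_{m\in\ZZ}w(m)z^m=A\,z^{l}\,e^{\gamma z+\gamma'/z}\prod_{j=1}^\infty(1+\alpha_jz)\Bigl(1+\frac{\alpha'_j}{z}\Bigr),
\end{equation}
where $A>0$, $l\in\ZZ$, $\gamma,\gamma',\alpha_j,\alpha'_j\ge0$ and $\sum_j(\alpha_j+\alpha_j')<\infty$. In other words, $w$ is proportional to the law of an integer plus a signed sum of independent Bernoulli and Poisson variables. These are the P\'olya frequency sequences of Edrei \cite{E} whose generating functions have no poles in $\CC\setminus\{0\}$. The class is invariant under translations. It contains:

\smallskip
(a) the \emph{two-point} weights, whose support is a pair of consecutive integers;

(b) the Gaussian weights, by the Jacobi triple product identity
$$
\sum_{m\in\ZZ}q^{m^2}z^m=\prod_{j=1}^\infty(1-q^{2j})(1+q^{2j-1}z)(1+q^{2j-1}z^{-1}),\qquad 0<q<1;
$$

(c) the Bessel weights $I_m(\beta)$ of the height function dual to the XY model, whose generating function is $e^{\beta(z+1/z)/2}$.

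\smallskip
In Theorems \ref{th2}--\ref{th4}, $G$ is any finite connected graph, and each edge carries its own admissible weight.

\begin{theorem}\label{th2}
Let $x,y\in V$, and let $X=h(x)-h(y)$ have mean $\mu$ and variance $\sigma^2>0$. Then, with an absolute constant $C$,
\begin{equation}\label{eq:BE}
d(X)\le\frac C\sigma\,,\qquad d_{\rm loc}(X)\le\frac{C}{\sigma^2}\,.
\end{equation}
Furthermore, for all real $t$,
\begin{gather}
\bigl|Ee^{itX}\bigr|\le e^{-\sigma^2(1-\cos t)},\label{eq:char}\\
\sigma^2\bigl(e^{-|t|}-1+|t|\bigr)\le\log Ee^{t(X-\mu)}\le\sigma^2\bigl(e^{|t|}-1-|t|\bigr).\label{eq:mgf}
\end{gather}
\end{theorem}

Thus, along any sequence of such models, either $X-\mu$ is tight or $X$ is asymptotically normal. The next theorem deals with several points at once. For $f\in\CC^V$ with $\sum_uf_u=0$, write $f\cdot h=\sum_uf_uh(u)$ and $\|f\|_1=\sum_u|f_u|$. Let $\kappa_k$ denote the $k$-th cumulant.

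\begin{theorem}\label{th3}
For every real $f$ with zero sum and every $k\ge3$,
\begin{equation}\label{eq:cum}
|\kappa_k(f\cdot h)|\le(k-1)\,(k-1)!\,\Bigl(\frac{\|f\|_1}{\pi}\Bigr)^{k-2}\Var(f\cdot h).
\end{equation}
Consequently, consider any sequence of models, and in the $n$-th model a vector $Y_n$ of $r$ height differences, with $r$ fixed. If $s_n\to\infty$ and the covariance matrix of $Y_n/s_n$ tends to a matrix $K$, then $(Y_n-EY_n)/s_n$ converges in distribution to the centred Gaussian vector with covariance $K$.
\end{theorem}

\begin{remark}\label{rm:other}
\normalfont Neither planarity nor any symmetry is assumed. Theorems \ref{th2} and \ref{th3} therefore apply to tilted boundary conditions, to tori, and to each realization of random couplings. They also apply to the discrete Gaussian chain on $\{-n,\dots,n\}$ with couplings $\beta|u-v|^{-\alpha}$ and zero values outside. (The edges from a given site to the outside combine into one Gaussian edge.) For $2<\alpha\le3$, the variance of $h(0)$ in this chain diverges for every $\beta$ \cite{CDL}, so $h(0)$ is asymptotically normal for every $\beta$. At high temperature, Gaussian scaling limits for such chains were obtained by Garban \cite{Ga}.
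\end{remark}

All these results come from the following theorem, which takes the place of the determinantal structure used in \cite{BS}. Set
$$
\Omega_V:=\Bigl\{\zeta\in\CC^V:\ \sum_u\zeta_u=0,\ \ \|\Imag\zeta\|_1<2\pi\Bigr\}.
$$

\begin{theorem}\label{th4}
\textup{(i)} The Laplace transform $Ee^{\zeta\cdot h}$ has no zeros in $\Omega_V$.

\textup{(ii)} For any $x,y\in V$, the law of $h(x)-h(y)$ is admissible. If all the weights have finite support, then $h(x)-h(y)$ is distributed as an integer plus a finite sum of independent Bernoulli variables.
\end{theorem}

\begin{remark}\label{rm:sharp}
\normalfont A graph with one edge shows that admissibility is necessary for (ii). With the weight ${\bf 1}_{\{0,1\}}$, it also shows that the constant $2\pi$ in (i) cannot be increased. The closest general result known to us is the log-concavity of the law of a height, proved by Sheffield \cite{Sh} for all log-concave weights. Log-concavity alone does not imply normality: consider one edge with the weight $e^{-\beta|m|}$ and let $\beta\to0$.
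\end{remark}

\head{3. REDUCTION TO TREE MODELS}

We prove Theorem \ref{th4} first for a class of models that is convenient for induction. A \emph{tree model} on a finite set $V$ consists of a tree with vertex set $V$, a pair of consecutive integers attached to each (directed) edge of the tree, and numbers $c_{uv}\ge0$ attached to all unordered pairs of distinct vertices. A height function is \emph{allowed} if its increment along every edge of the tree belongs to the attached pair. There are exactly $2^{|V|-1}$ allowed height functions. For $\zeta\in\CC^V$ with zero sum, put
\begin{equation}\label{eq:Z}
Z(\zeta):=\sum_{h\ {\rm allowed}}\exp\Bigl(-\sum_{\{u,v\}}c_{uv}\bigl(h(u)-h(v)\bigr)^2+\zeta\cdot h\Bigr).
\end{equation}

\begin{theorem}\label{th5}
For every tree model, $Z(\zeta)\ne0$ for all $\zeta\in\Omega_V$.
\end{theorem}

The proof is given in Sect.~4. Here we deduce Theorem \ref{th4}. The set $\Omega_V$ is convex and invariant under real translations with zero sum. We shall use Hurwitz's theorem: a locally uniform limit of zero-free holomorphic functions on $\Omega_V$ is either zero-free or identically zero. Our limits will be positive at $\zeta=0$, which rules out the second case.

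\smallskip
\emph{Step 1: two-point weights.} Let $w_e(m)=A_e\alpha_e^{m}$ for $m\in\{a_e,a_e+1\}$, and $w_e(m)=0$ otherwise. Choose a spanning tree of $G$. On each edge outside the tree, replace $w_e(m)$ by
$$
A_e\alpha_e^{m}\exp\bigl(-M(m-a_e)(m-a_e-1)\bigr),\qquad M>0.
$$
The unnormalized Laplace transform is now a positive multiple of $Z(\zeta+\xi)$ for a tree model, where the real vector $\xi$ collects the terms linear in $h$. By Theorem \ref{th5} it has no zeros in $\Omega_V$. As $M\to\infty$, the new weights tend to the original ones. The sum is finite, so the convergence is locally uniform in $\zeta$, and (i) follows.

\smallskip
\emph{Step 2: finite products.} Suppose that the generating function of each $w_e$ is a product of finitely many generating functions of two-point weights. Replace $e$ by a path whose edges carry these weights. Summing over the heights at the new vertices restores $w_e$. Apply Step~1 with $\zeta_u=0$ at the new vertices to get (i).

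\smallskip
\emph{Step 3: general weights.} Let $W(z)$ be the function (\ref{eq:adm}). Approximate it by
$$
W_N(z):=Az^l\Bigl(1+\frac zN\Bigr)\Bigl(1+\frac{\gamma z}{N}\Bigr)^{N}\Bigl(1+\frac{\gamma'}{Nz}\Bigr)^{N}\prod_{j=1}^N(1+\alpha_jz)\Bigl(1+\frac{\alpha'_j}{z}\Bigr),
$$
which is of the type considered in Step~2. The coefficients of $W_N$ converge to those of $W$ and are bounded by those of $e^zW(z)$. The latter coefficients are bounded and have all exponential moments. A height function is determined by its increments along a spanning tree, so dominated convergence applies to the sums defining the Laplace transforms. Hence, for large $N$ the approximating models are well defined, and their Laplace transforms converge to $Ee^{\zeta\cdot h}$ locally uniformly in $\zeta$. This proves (i). It also shows that all moments converge.

\smallskip
\emph{Step 4: the Bernoulli representation.} Let $x\ne y$, and let $\delta_u$ denote the unit vectors of $\RR^V$. Taking $\zeta=(\log z)(\delta_x-\delta_y)$ in (i), we see that $Ez^{X}$, where $X=h(x)-h(y)$, has no zeros in the slit plane
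$$
D:=\CC\setminus(-\infty,0].
$$
If the weights have finite support, $Ez^X$ is a Laurent polynomial. It then equals a power of $z$ times a product of factors $1-p+pz$ with $0<p<1$, which is the second assertion of (ii).

In general, let $X_N$ be the height difference in the $N$-th approximating model. Replacing each Bernoulli variable with $p>1/2$ by one minus its complement, we can write
$$
Ez^{X_N}=z^{l_N}\prod_j\bigl(1+p_{N,j}(z-1)\bigr)\prod_j\bigl(1+p'_{N,j}(z^{-1}-1)\bigr),
$$
where both sequences of parameters lie in $[0,1/2]$ and are nonincreasing in $j$. Their total sum is at most $2\Var X_N$, which is bounded. Since $EX_N$ is bounded too, so is $l_N$. Along a subsequence, $l_N$ is constant, $p_{N,j}\to p_j$ for every $j$, and $\sum_jp_{N,j}\to\gamma+\sum_jp_j$ with some $\gamma\ge0$. Since $p_{N,j}=O(1/j)$ uniformly in $N$, the first product converges to $e^{\gamma(z-1)}\prod_j(1+p_j(z-1))$. The second product is treated in the same way. Thus $Ez^X$ has the form (\ref{eq:adm}), and Theorem \ref{th4} is proved.

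\head{4. PROOF OF THEOREM 5}

The proof is by induction on $|V|$ and runs in a cycle. Non-vanishing on $\Omega_V$ implies that the argument of a two-point generating function is monotone in the boundary conditions. This monotonicity gives the non-vanishing of two-point functions for models with one more vertex. A convexity property of zero-free regions then recovers the whole of $\Omega_V$. Comparing two polynomials obtained by conditioning on one variable is a familiar device from the work of Heilmann and Lieb \cite{HL} and of Chudnovsky and Seymour \cite{CS}.

We begin with the convexity property. It is a form of Bochner's tube theorem (see \cite[Sect.~2.5]{Ho}), and we include the proof by the classical method of analytic discs.

\begin{lemma}\label{lm1}
Let $F$ be an entire function on the space $\{\zeta\in\CC^V:\sum_u\zeta_u=0\}$. Suppose that
$$
F\bigl(\xi+i\varphi(\delta_x-\delta_y)\bigr)\ne0
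$$
for all real $\xi$ with zero sum, all $x,y\in V$ and all $\varphi\in[0,\pi)$. Then $F$ has no zeros in $\Omega_V$.
\end{lemma}

\begin{proof}
Let $\xi+i\theta\in\Omega_V$, with $\xi,\theta$ real and $\theta\ne0$. By matching the positive and negative parts of $\theta$, write it as a finite sum
$$
\theta=\sum_jt_j(\delta_{x_j}-\delta_{y_j}),\qquad t_j>0,\qquad \sum_jt_j=\tfrac12\|\theta\|_1<\pi.
$$
Choose disjoint arcs of the unit circle such that the $j$-th arc occupies a fraction greater than $t_j/\pi$ of the circle. Let $b_j$ be a smooth function supported in this arc, with $0\le b_j<\pi$ and with mean value $t_j$ over the circle. In terms of its Fourier coefficients, define
$$
g_j(\tau):=i\Bigl(\hat b_j(0)+2\sum_{k\ge1}\hat b_j(k)\tau^k\Bigr),\qquad|\tau|\le1.
$$
This function is holomorphic in the disc and continuous in the closed disc. Also, $g_j(0)=it_j$, and $\Imag g_j=b_j$ on the circle. For $0\le s\le1$, set
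$$
F_s(\tau):=F\Bigl(\xi+s\sum_jg_j(\tau)(\delta_{x_j}-\delta_{y_j})\Bigr).
$$
At each point of the circle, at most one of the $b_j$ is nonzero. By the hypothesis, $F_s$ has no zeros on the circle. The argument principle shows that the number of its zeros in the disc does not depend on $s$. Since $F_0$ is a nonzero constant, we obtain $F(\xi+i\theta)=F_1(0)\ne0$.
\end{proof}

Next, fix a tree model, a root $o\in V$ and a vertex $x\ne o$. Normalize the heights by $h(o)=0$. For real numbers $\xi_u$ $(u\ne o)$, which we call \emph{fields}, define the \emph{two-point function}
\begin{equation}\label{eq:Q}
Q(z):=\sum_{h\ {\rm allowed}}\exp\Bigl(-\sum_{\{u,v\}}c_{uv}\bigl(h(u)-h(v)\bigr)^2+\sum_{u\ne o}\xi_uh(u)\Bigr)z^{h(x)}.
\end{equation}
It equals $Z\bigl(\xi+(\log z)(\delta_x-\delta_o)\bigr)$, where $\xi_o:=-\sum_{u\ne o}\xi_u$.

If a holomorphic function $Q$ has no zeros in $D$ and is positive on $(0,\infty)$, let $\Arg Q$ be the continuous branch of its argument on $D$ that vanishes on $(0,\infty)$. This branch does not change when $Q$ is multiplied by a positive constant. It depends continuously on $Q$ under locally uniform convergence within this class of functions.

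\begin{lemma}\label{lm2}
Suppose that Theorem $\ref{th5}$ holds for all tree models on $V$. Fix $z=\rho e^{i\varphi}$ with $\rho>0$ and $0<\varphi<\pi$. Then $\Arg Q(z)$ does not decrease under either of the following operations:

\textup{(a)} increasing one of the fields $\xi_u$;

\textup{(b)} for a neighbour $u$ of $o$ in the tree, replacing the constraint $h(u)\in\{m,m+1\}$ by $h(u)\in\{m+1,m+2\}$.
\end{lemma}

\begin{proof}
By the assumption, all two-point functions on $V$ are zero-free in $D$, so their arguments are defined.

(a) Insert the factor $s^{h(u)}$ into the sum (\ref{eq:Q}), and regard the result as a Laurent polynomial $R(s)$. Let $s=|s|e^{-i\psi}$ with $0\le\psi<\pi$. Then $R(s)=Z(\zeta)$ for a vector $\zeta$ with
$$
\Imag\zeta=\varphi\delta_x-\psi\delta_u+(\psi-\varphi)\delta_o,\qquad\|\Imag\zeta\|_1\le2\max\{\varphi,\psi\}<2\pi.
$$
Hence $R(s)\ne0$ for these $s$. Therefore, the nonzero roots $s_k$ of $R$ are not positive reals and satisfy $\Imag s_k\ge0$. For $s>0$, it follows that
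$$
\frac{d}{ds}\arg R(s)=\sum_k\Imag\frac1{s-s_k}=\sum_k\frac{\Imag s_k}{|s-s_k|^2}\ge0.
$$
Since the factor $s^{h(u)}$ adds $\log s$ to $\xi_u$, this proves (a).

(b) For $l\in\ZZ$, let $Q_l$ be the sum (\ref{eq:Q}) in which the constraint on the edge $ou$ is replaced by $h(u)=l$. This sum is nonempty, because the increments along the other edges of the tree can be chosen freely. For $s>0$, the function $Q_l+sQ_{l+1}$ is a positive multiple of a two-point function with the field $\xi_u+\log s$ at $u$. Thus it is zero-free in $D$, and by (a) its argument at $z$ is nondecreasing in $s$. Let $s\to0$ and, after dividing by $s$, let $s\to\infty$. By Hurwitz's theorem, $Q_l$ and $Q_{l+1}$ are zero-free in $D$, and at the point $z$
$$
\Arg Q_l\le\Arg(Q_l+Q_{l+1})\le\Arg Q_{l+1}.
$$
Using this for $l=m$ and $l=m+1$, we get
$$
\Arg(Q_m+Q_{m+1})\le\Arg Q_{m+1}\le\Arg(Q_{m+1}+Q_{m+2}),
$$
which is (b).
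\end{proof}

We can now carry out the induction. For $|V|=1$ we have $Z=1$. Let $|V|\ge2$, and assume Theorem \ref{th5} for all smaller vertex sets. The function $Z$ is positive at real points. By Lemma \ref{lm1}, it is therefore enough to prove that
\begin{equation}\label{eq:goal}
Q(z)\ne0,\qquad z=\rho e^{i\varphi},\quad\rho>0,\quad0<\varphi<\pi,
\end{equation}
for every choice of the root $o$, the vertex $x\ne o$ and the fields.

Choose a neighbour $v$ of $o$ in the tree, and let $h(v)-h(o)\in\{a,a+1\}$ be the constraint on the edge $ov$. If $v=x$, then $Q(z)=A_0z^a+A_1z^{a+1}$ with $A_0,A_1>0$, and (\ref{eq:goal}) is clear.

Suppose that $v\ne x$, and put $V':=V\setminus\{o,v\}$. For arbitrary integers $j,k$, define
$$
Q_{j,k}(z):=\sum_h\exp\Bigl(-\sum_{\{u,u'\}\ne\{o,v\}}c_{uu'}\bigl(h(u)-h(u')\bigr)^2+\sum_{u\in V'}\xi_uh(u)\Bigr)z^{h(x)}.
$$
Here the sum runs over the maps $h:V\to\ZZ$ with $h(o)=j$ and $h(v)=k$ that satisfy the constraints on all edges of the tree except $ov$. Splitting (\ref{eq:Q}) according to the value of $h(v)$ gives
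\begin{equation}\label{eq:split}
Q=A_0\,Q_{0,a}+A_1\,Q_{0,a+1},\qquad A_0,A_1>0.
\end{equation}
Raising all heights by one gives
\begin{equation}\label{eq:shift}
Q_{1,a+1}(z)=A_2\,z\,Q_{0,a}(z),\qquad A_2>0.
\end{equation}

Contract the edge $ov$ to a new root of height $0$. The result is a tree on $|V|-1$ vertices. For $u\in V'$ we have
$$
-c_{uo}(h(u)-j)^2-c_{uv}(h(u)-k)^2=-(c_{uo}+c_{uv})\,h(u)^2+2(jc_{uo}+kc_{uv})\,h(u)+{\rm const}.
$$
Hence $Q_{j,k}$ is a positive multiple of a two-point function of a tree model on the contracted tree. The indices $j,k$ enter this model in just two ways. The field at $u$ equals $\xi_u+2(jc_{uo}+kc_{uv})$, and the pairs of allowed values at the former neighbours of $o$ and of $v$ are translated by $j$ and by $k$, respectively.

Consequently, increasing $j$ or $k$ by one amounts to a finite sequence of the operations (a) and (b) of Lemma \ref{lm2}. That lemma applies by the induction hypothesis. Together with (\ref{eq:shift}), it yields
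$$
\Arg Q_{0,a}(z)\le\Arg Q_{0,a+1}(z)\le\Arg Q_{1,a+1}(z)=\Arg Q_{0,a}(z)+\varphi.
$$
So the two terms in (\ref{eq:split}) are nonzero complex numbers whose arguments differ by at most $\varphi<\pi$. Their sum cannot vanish. This proves (\ref{eq:goal}) and completes the proof of Theorem \ref{th5}.

\head{5. PROOFS OF THE LIMIT THEOREMS}

By Step~3 of Sect.~3, any model with admissible weights is a limit, in distribution and with all ordinary and exponential moments, of models whose admissible weights have finite support. The inequalities (\ref{eq:BE})--(\ref{eq:cum}) pass to such limits. In proving them we may thus assume that $h$ takes finitely many values.

\medskip
\emph{Proof of Theorem $\ref{th2}$.} By Theorem \ref{th4}, $X$ is an integer plus a sum of independent Bernoulli variables $B_j$ with parameters $p_j$, and $\sigma^2=\sum_jp_j(1-p_j)$. The estimates for such sums are classical (see \cite{Ha,Pi}); we recall the arguments.

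Since $E|B_j-p_j|^3\le p_j(1-p_j)$, the Berry--Esseen theorem gives the first bound in (\ref{eq:BE}). The identity
$$
|1-p+pe^{it}|^2=1-2p(1-p)(1-\cos t)
$$
gives (\ref{eq:char}). For $\ell(t):=\log(1-p+pe^t)$ we have
\begin{equation}\label{eq:ell}
\ell''(t)=\frac{p(1-p)e^t}{(1-p+pe^t)^2}\,,\qquad
\ell'''(t)=\ell''(t)\,\frac{1-p-pe^t}{1-p+pe^t}\,.
\end{equation}
Thus $L(t):=\log Ee^{t(X-\mu)}$ satisfies $|L'''|\le L''$ on $\RR$. It follows that $\sigma^2e^{-|t|}\le L''(t)\le\sigma^2e^{|t|}$, and integrating twice we get (\ref{eq:mgf}).

For real $t$ with $|t|\le1$, formula (\ref{eq:ell}) shows that $|\ell'''(it)|\le Cp(1-p)$. Hence $|L(it)+\sigma^2t^2/2|\le C\sigma^2|t|^3$. By (\ref{eq:char}), both $|Ee^{it(X-\mu)}|$ and $e^{-\sigma^2t^2/2}$ are at most $e^{-2\sigma^2t^2/\pi^2}$ for $|t|\le\pi$, and the second function obeys this bound for all $t$. Fourier inversion now gives
$$
d_{\rm loc}(X)\le C\int_0^1\sigma^2t^3e^{-2\sigma^2t^2/\pi^2}\,dt+C\int_1^\infty e^{-2\sigma^2t^2/\pi^2}\,dt\le\frac{C'}{\sigma^2}\,.
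$$
\hfill$\square$

\medskip
\emph{Proof of Theorems $\ref{th1}$ and $1'$.} The Gaussian weights are admissible. Theorem \ref{th1} follows from (\ref{eq:BE}), Remark \ref{rm:bc} and the lower bound in (\ref{eq:log}), since $Eh(0)=0$ by symmetry.

For the six-vertex model, write $H(u)=2h(u)+\epsilon(u)$, where $\epsilon(u)$ equals $0$ at even sites and $1$ at odd sites. Then $h$ is integer-valued and vanishes on the boundary. The constraint on $H$ says that $h(u)-h(v)\in\{0,1\}$ whenever $u$ is even and $v$ is an adjacent odd site. This is a two-point weight.

Let $m_1,m_2$ be the increments of $h$ along the two diagonals of a unit square. They lie in $\{-1,0,1\}$, and at least one of them is zero. The square therefore contributes the factor $c^{\,1-m_1^2-m_2^2}$ to $c^{N(H)}$. For $c>1$ this amounts to adding the diagonals as edges with the Gaussian weight $c^{-m^2}$, and for $c=1$ no edges are added. So the law of $h$ has the form (\ref{eq:P}) with admissible weights. Since $h(0)=H(0)/2$, Theorem $1'$ follows from (\ref{eq:BE}) and the variance bound of \cite{DKMO}.\hfill$\square$

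\medskip
\emph{Proof of Theorem $\ref{th3}$.} We use a reflection argument due to Michelen and Sahasrabudhe \cite{MS} (see also \cite{EF}). Assume that $X=f\cdot h$ is not constant, and put $R=\pi/\|f\|_1$. By Theorem \ref{th4}\,(i), the function $L(t)=\log Ee^{tX}$ is holomorphic in the strip $|\Imag t|<2R$. Its real part $U(s,\eta):=\log|Ee^{(s+i\eta)X}|$ is harmonic there, and $U(s,\eta)\le U(s,0)$.

Fix $\eta_0\in(0,R)$ and consider the harmonic function
$$
U(s,\eta)-U(s,2\eta_0-\eta),\qquad s\in\RR,\quad0\le\eta\le\eta_0.
$$
It is nonnegative for $\eta=0$ and vanishes for $\eta=\eta_0$. It also tends to zero uniformly in $\eta$ as $s\to\pm\infty$, because the extreme values of $X$ dominate the expectation. By the maximum principle it is nonnegative, and so $\partial_\eta U(s,\eta_0)\le0$. Since $\partial_\eta U=-\Imag L'$, we conclude that $\Imag L'(t)\ge0$ for $0<\Imag t<R$.

The Taylor coefficients $a_j=\kappa_{j+1}(X)/j!$ of $L'$ are real. Hence, for $0<\rho<R$ and $j\ge1$,
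$$
a_j\rho^j=\frac2\pi\int_0^\pi\Imag L'(\rho e^{i\vartheta})\sin j\vartheta\,d\vartheta.
$$
The inequality $|\sin j\vartheta|\le j\sin\vartheta$ gives $|a_j|\rho^j\le ja_1\rho$. Letting $\rho\to R$ and taking $j=k-1$, we obtain (\ref{eq:cum}).

Finally, a fixed linear combination of the coordinates of $Y_n$ has the form $f_n\cdot h$ with $\|f_n\|_1$ bounded. After division by $s_n$ its variance converges, and by (\ref{eq:cum}) its cumulant of order $k\ge3$ is $O(s_n^{2-k})$. The method of moments and the Cram\'er--Wold device complete the proof.\hfill$\square$

\head{6. LINK WITH THE DETERMINANTAL CASE\\ AND WITH THE FREE FIELD}

In the setting of \cite{BS}, the generating function of the particle count is the Fredholm determinant $\det(I+(z-1)K)$. Its zeros are negative because $K$ is self-adjoint and $0\le K\le I$. The central limit theorem uses nothing about $K$ except the position of these zeros and the size of the variance. The same observation underlies the work of Harper \cite{Ha} and of Lebowitz, Pittel, Ruelle and Speer \cite{LPRS}. In our proof, self-adjointness is replaced by two properties of height functions: monotonicity in the boundary conditions (Lemma \ref{lm2}) and invariance under a common shift of all heights (formula (\ref{eq:shift})).

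As in the Plancherel case, the pointwise theorem and the convergence to a generalized Gaussian field are different statements. Theorem \ref{th3} gives asymptotic normality of $f\cdot h$ whenever its variance is much larger than $\|f\|_1^2$. For the discrete Gaussian model with $\beta\le\beta_c$, this implies that all subsequential limits of finitely many heights divided by $\sqrt{\log n}$ are jointly Gaussian, wherever the points are placed. If $f$ is a smooth macroscopic test function in the plane, however, the variance is at most of the order of $\|f\|_1^2$, and (\ref{eq:cum}) only shows that the cumulants are bounded. Thus we do not prove convergence to the Gaussian free field, nor do we determine the limit of $\sigma_n^2/\log n$.

\end{document}
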